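\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A discrete time crystal with infinite lifetime:\\ exact localization of driven almost periodic spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A discrete time crystal responds to a periodic drive with a multiple of its period, forever and without fine-tuning. For closed systems with generic short-range interactions, the available theorems give long but finite lifetimes. We prove an infinite lifetime for an infinite Ising chain driven by imperfect spin flips. The couplings are limit-periodic or quasi-periodic, drawn from an explicit ensemble. For any translation-invariant finite-range perturbation of small strength $\eps$, with probability close to one, a quasi-local automorphism conjugates the dynamics to a classical one, and $\|Z_x(n)-(-1)^nZ_x\|\le2\sqrt\eps$ for all sites $x$ and times $n$. The same proof gives many-body localization at all energies for static chains in such fields. No assumption on level statistics is made. Independent couplings and smooth quasi-periodic couplings are not covered.
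\end{abstract}

\section{Introduction}

\subsection{Phases that break time-translation symmetry}

An interacting system that is shaken periodically will normally absorb energy until its initial condition is forgotten. In 2016 it was proposed that a spin chain can avoid this in a conspicuous way \cite{KLMS,EBN16,vKKS}. Its magnetization changes sign after every period and never decays, although the pulses that flip the spins are inaccurate and the spins interact. Such a chain is called a \emph{discrete time crystal}. Its signatures have been observed in quantum simulators \cite{Mi}.

The proposal rests on many-body localization (MBL) of a driven chain \cite{Ponte,ADH}, that is, on a full set of exact quasi-local integrals of motion. We construct these integrals for a class of infinite chains. We obtain period doubling in operator norm, so no initial state has to be chosen and no average has to be taken.

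\subsection{Long or infinite lifetimes}

One group of rigorous results concerns long times. At high driving frequency, heating takes an exponentially long time \cite{ADHH}, and prethermal time crystals exist up to that time \cite{EBN17}. For static disordered chains, De Roeck, Huveneers, Meeus and Pro\'sniak \cite{DHMP} construct integrals of motion with superpolynomial lifetime. Related normal forms give slow spreading of information in non-resonant and quasi-periodic fields \cite{MLL,Sun}.

A second group concerns infinite times in static chains. Imbrie \cite{Imbrie} derives MBL from an assumption on level statistics. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} need no such assumption, and prove MBL on a set of disorder realizations whose probability is at least exponentially small in the length; see also \cite{Huv}. This is the result closest to ours. Localization is also known in fixed energy intervals at the bottom of the spectrum of the random XXZ chain \cite{EK}, and in ground states of quasi-periodic fermion chains \cite{Mas}.

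We know of no earlier proof of an infinite lifetime for a closed short-range time crystal under generic perturbations. Nor do we know of one for MBL at all energies in a quasi-periodic chain, which was proposed in \cite{Iyer}.

\subsection{Robustness}

Exact period doubling is easy to engineer, as Section \ref{sec:ex} recalls. The issue is whether it survives a perturbation that has no symmetry and no solvable structure. Our statement has the form that is usual for localization: the perturbation is fixed first, and then most couplings are good. The exceptional set depends on the perturbation. Its probability is small for the infinite chain as a whole.

\subsection{Importance of almost periodicity}

Independent couplings produce resonant regions of every size. These are the main obstacle to a proof of MBL, and the possible seeds of avalanches \cite{DH}. An almost periodic sequence has few different local environments at a given precision, so one can hope that none of them is resonant.

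For one particle this was realized by P\"oschel \cite{Poschel} for limit-periodic potentials, and by Chulaevsky \cite{Chul} for quasi-periodic potentials with random Haar coefficients. Our ensembles are modelled on theirs. From \cite{DHMP} we take the key idea of the proof. Off-diagonal terms are eliminated one local term at a time, so that a resonance is a local event, decided on an interval whose length is set by the order of the term. We carry this elimination to infinite order.

\section{Simple but fragile examples}\label{sec:ex}

\subsection{Setup for driven chains}

We consider spins $1/2$ on $\Z$, with Pauli matrices $X_x,Z_x$. The letter $I$ denotes a finite interval with $|I|$ sites. An \emph{interaction} is a formal sum $\sum_IF_I$, with $F_I$ supported in $I$. If $\sup_x\sum_{I\ni x}e^{|I|}\|F_I\|<\infty$, a Hermitian interaction generates a dynamics on the quasi-local algebra, also when it depends on time \cite{NSY}.

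During one period, $0\le t<1$, the Hamiltonian is
\begin{equation}\label{eq:H}
H(t)=D_0+\eps\sum_xV_x(t,\xi),\qquad D_0=\sum_x\xi_xS_x,\qquad \xi_x\in\mathbb R .
\end{equation}
At the end of the period an automorphism $\Gamma$ is applied. There are two cases:
\begin{itemize}
\item[(F)] \emph{Fields:} $S_x=Z_x$, and $\Gamma$ is the identity.
\item[(B)] \emph{Bonds:} $S_x=Z_xZ_{x+1}$, and $\Gamma$ is conjugation by $\prod_xX_x$.
\end{itemize}
The term $V_x$ is supported in $[x,x+R-1]$ and may depend on the couplings $\xi_y$ in that interval. It is analytic in them for $|\xi_y|<4$, has norm at most one there, and is Hermitian for real $\xi$. It is piecewise continuous in $t$, with finitely many break points that do not depend on $x$. We call $V$ \emph{homogeneous} if the $V_x$ are translates of each other.

Let $\cU_t$ be the Heisenberg evolution, $\partial_t\cU_t(O)=\cU_t(\iu[H(t),O])$. One period is described by the Floquet map
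\[
\cF=\cU_1\circ\Gamma .
\]

This includes the usual kicked chains. Let $P(t)$ be any bounded finite-range interaction and take $V(t)=e^{-\iu(t-1)D_0}P(t)e^{\iu(t-1)D_0}$. After a change of $R$ and a rescaling of $\eps$, this satisfies our assumptions. In case (B) the Floquet unitary is then, formally,
\[
\Big(\prod_xX_x\Big)\,\mathcal Te^{-\iu\eps\int_0^1P(t)dt}\,e^{-\iu\sum_x\xi_xZ_xZ_{x+1}} .
\]
For $P=-\sum_xX_x$ this is the Ising chain kicked by pulses of angle $\pi-2\eps$.

\subsection{Perfect pulses, bare or dressed}

In case (B) with $\eps=0$ we have $\cF(Z_x)=-Z_x$. More generally, let $D$ be an interaction that is diagonal in the $Z$-basis and invariant under $\Gamma$, and let $\cD_t$ be its dynamics. For any locality-preserving automorphism $\Theta$, the map
\begin{equation}\label{eq:dressed}
\Theta^{-1}\circ\cD_1\circ\Gamma\circ\Theta
\end{equation}
sends $\Theta^{-1}(Z_x)$ to its negative. It may look complicated, but it oscillates forever.

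\subsection{Fragility of the examples}

Nothing in these constructions makes them stable. For $\xi=0$, a pulse error $\eps$ rotates every spin a little too little, and the oscillation gets out of step with $(-1)^n$ after about $1/\eps$ periods. We shall show that for suitable $\xi$ the perturbed map is again of the form \eqref{eq:dressed}.

\section{Results}

We first describe the couplings. A \emph{colouring} is a sequence $k=(k_j)_{j\ge0}$ of maps $k_j:\Z\to\mathbb N$. We fix a shift-invariant set $\mathcal K$ of colourings and constants $B,\gamma>0$ such that:
\begin{itemize}
\item[(C1)] $k_j(x)\ne k_j(y)$ whenever $0<|x-y|\le2^{\gamma j}/B$.
\item[(C2)] As $k$ ranges over $\mathcal K$, there are at most $BK2^j$ different words $(k_i(x))_{i\le j,\,1\le x\le K}$.
\end{itemize}
Fix $A\ge20$, let the $\zeta_{j,n}$ be independent and uniform on $[-1,1]$, and set
\begin{equation}\label{eq:xi}
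\xi_x=\sum_{j\ge0}2^{-Aj}\zeta_{j,k_j(x)} .
\end{equation}
There are two main examples, each for any integer $p\ge1$.

\emph{Limit-periodic couplings.} Take $k_j(x)=x\bmod p2^j$, and its shifts. Then $\xi$ is a uniform limit of periodic sequences, and (C1), (C2) are clear.

\emph{Quasi-periodic couplings.} Take $k_j(x)=\lfloor p2^j\{\theta+x\omega\}\rfloor$, with $\omega$ Diophantine and $\theta$ ranging over the circle. Then $\xi_x=f(\theta+x\omega)$ for one random function $f$, which has bounded variation and is discontinuous. Condition (C1) follows from the Diophantine bound. Condition (C2) holds because the word is constant in $\theta$ on each of at most $Kp2^j$ arcs.

\subsection{Exact integrals of motion}

\begin{theorem}[Localization for all times]\label{thm:main}
There is $\eps_*>0$, depending only on $R,A,B,\gamma$, with the following property. Let $V$ be homogeneous and $0<\eps\le\eps_*$. With probability at least $1-\eps^{1/1000}$ over $\zeta$, for every $k\in\mathcal K$ there are an automorphism $\Theta$ and an interaction $D$, with dynamics $\cD_t$, such that:
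\begin{enumerate}
\item The Floquet map is $\cF=\Theta^{-1}\circ\cD_1\circ\Gamma\circ\Theta$.
\item The terms of $D$ are Hermitian, diagonal in the $Z$-basis and $\Gamma$-invariant, and
\[
\sup_x\sum_{I\ni x}e^{|I|}\|(D-D_0)_I\|\le\sqrt\eps .
\]
\item If $O$ is supported at $x$, then $\Theta^{\pm1}(O)-O=\sum_{I\ni x}O^\pm_I$, with $O_I^\pm$ supported in $I$ and
\[
\sum_Ie^{|I|}\|O^\pm_I\|\le\sqrt\eps\,\|O\| .
\]
\item The operators $\tau_x=\Theta^{-1}(Z_x)$ commute, square to one, and generate a maximal commutative subalgebra. They satisfy $\cF(\tau_x)=\tau_x$ in case (F), and $\cF(\tau_x)=-\tau_x$ in case (B).
\item In case (F), if $V$ does not depend on time, then $\cU_t=\Theta^{-1}\circ\cD_t\circ\Theta$ for all real $t$.
\end{enumerate}
\end{theorem}

The bounds are uniform along the chain and, in the quasi-periodic example, hold for every phase $\theta$. The period of the drive is comparable to the inverse couplings, so this is not a high-frequency regime. Item 5 is MBL at all energies for a static chain. We have not tried to optimize $\eps_*$ or the exponents.

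\subsection{Period doubling and slowness of spreading}

\begin{theorem}[Time crystal]\label{thm:dtc}
Assume the conclusions of Theorem \ref{thm:main}. In case (B),
\[
\|\cF^n(Z_x)-(-1)^nZ_x\|\le2\sqrt\eps\qquad\text{for all }x,n\in\Z .
\]
In case (F) the same holds without the factor $(-1)^n$. In both cases, if $O,O'$ are supported at single sites a distance $r$ apart, then
\[
\|[\cF^n(O),O']\|\le C(1+|n|)e^{-r/3}\|O\|\|O'\| .
\]
\end{theorem}

In particular, in case (B) a chain prepared in any configuration of up and down spins shows period doubling forever, with an amplitude close to one.

\subsection{Other couplings}

The next result needs neither homogeneity nor almost periodicity.

\begin{theorem}[Nearby localized chains]\label{thm:dense}
There is $\eps_*>0$, depending only on $R$, such that for $0<\eps\le\eps_*$, every $V$ and every real sequence $|\xi^0_x|\le2$, there is a real sequence $\xi$ with $\sup_x|\xi_x-\xi^0_x|\le\eps^{1/40}$ for which items 1--5 of Theorem \ref{thm:main} hold.
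\end{theorem}

For static chains this is close to what compactness yields from \cite{DGHP}. One may take for $\xi^0$ a sample of independent couplings, or Aubry--Andr\'e couplings. The theorem then applies to a small modification of these sequences. It says nothing about the sequences themselves.

\section{Cartoon of the proof}

This section is motivation only, and we describe the static case.

\subsection{Perturbative transformation}

Write $H=D+V$ with $D$ diagonal. A local term of $V$ that takes the configuration $\sigma$ to $\sigma'$ is removed, to first order, by a rotation whose generator is that term divided by $D(\sigma')-D(\sigma)$. If all denominators exceed $\delta$, the new perturbation has size $V^2/\delta$.

A term on $m$ sites has exponentially many possible denominators, so some of them are exponentially small in $m$. In \cite{DHMP} one threshold is used at all orders, and the procedure stops at an order logarithmic in the coupling. To continue, one must lower the threshold and absorb the diagonal terms in $D$. If every denominator is then estimated by its worst value, a fixed amount of the exponential decay rate is lost at each scale, and nothing remains after finitely many scales.

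\subsection{Treatment of resonant terms}

Imbrie \cite{Imbrie} overcomes this by estimating fractional moments of products of denominators, in the spirit of \cite{AM}; see also \cite{DGHP}. We use fractional powers in a way that involves only one denominator at a time.

We give every local term $a$ a \emph{mass} $m(a)$, with total mass at most one at each site. The coefficient of $a$ is measured in units of $m(a)^q$, for a large fixed $q$. The masses at a given scale depend only on a coarse approximation of the couplings. The next digits of the couplings are independent of them, and they make a given term resonant with probability about $\delta^{1/5}$.

Typically, then, the resonant terms have total mass below $\delta^{1/10}$. We leave these terms in $V$ and multiply their masses by $\delta^{-1/10}$, which we can afford. In the new units they have shrunk by the factor $\delta^{q/10}$. This keeps up with a Newton iteration and costs no spatial decay.

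By (C2), the mass condition has to be checked in only about $\delta^{-6/(5A)}$ environments. A union bound therefore excludes a failure anywhere on the chain.

\subsection{Roadmap of the proof}

Section \ref{sec:scheme} defines the iteration. Section \ref{sec:bounds} shows that it can be continued as long as the mass condition holds. Section \ref{sec:end} estimates the probability of that condition and takes the limit. One counting lemma is proved in the Appendix.

\section{Inductive diagonalization of the drive}\label{sec:scheme}

We extend $H$ to a $2$-periodic function of time by $H(t+1)=\Gamma(H(t))$. We call this relation the \emph{twisted symmetry}, as in \cite{EHD}.

\subsection{Labels and masses}

A \emph{label} is a triple $a=(I_a,\sigma,\sigma')$, with $I_a$ an interval and $\sigma,\sigma'\in\{\pm1\}^{I_a}$. It stands for the matrix unit
\[
e_a=\bigotimes_{x\in I_a}|\sigma'_x\rangle\langle\sigma_x| .
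\]
We write $|a|=|I_a|$, and $a\ni x$ for $x\in I_a$. The label \emph{flips} the sites where $\sigma_x\ne\sigma'_x$, and it is \emph{diagonal} if it flips none.

A list of labels is \emph{connected} if the overlap graph of its intervals is connected. The product of its matrix units, in any order, is then zero or equals $e_c$, with $I_c$ the union of the intervals. In the second case we call $c$ a \emph{product} of the list.

Interactions are written as $F=\sum_aF_ae_a$. Commutators are expanded over overlapping pairs of labels, each product being assigned the union of the two intervals. We identify interactions that have the same commutators with local observables, while norms refer to the representation at hand. All series below converge absolutely, so the usual identities for commutators apply.

A \emph{mass} is a positive function $m$ on labels with $\sum_{a\ni x}m(a)\le1$ for all $x$. An example is $u(a)=16^{-|a|}$, since $\sum_nn4^{-n}<1$. For a mass $m$ and a number $L\ge36$, define
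\begin{equation}\label{eq:star}
m^*(c)=\sum_M\ \prod_{b\in M}L^{-4}e^{-|b|/L}m(b).
\end{equation}
The sum is over all connected finite multisets $M$ of labels of which $c$ is a product, including $M=\{c\}$.

\begin{lemma}\label{lem:star}
The function $m^*$ is a mass.
\end{lemma}

The proof is in the Appendix. Note that $m^*(c)$ involves only labels inside $I_c$.

\subsection{Scales}

We set $q=220$, $\mu_*=100q$ and $\delta_0=\eps^{1/31}$. For $s\ge-1$ we put
\[
\delta_s=\delta_0^{(3/2)^s},\qquad L_s=\log(1/\delta_s),\qquad\rho_s=\delta_s^{6/5},\qquad\ell_s=\lceil2L_s/\mu_*\rceil,\qquad\Delta_s=q/L_s .
\]
The decay rates are $\mu_0=\mu_*+1$ and $\mu_{s+1}=\mu_s-6\Delta_s$. For small $\eps$ they all exceed $\mu_*$.

Constants $C$ may depend on $R,A,B,\gamma$, but not on $s,\eps,V$. We take $\eps$ small enough that the powers $CL_s^C$ occurring below are smaller than the fixed negative powers of $\delta_s$ with which they are compared.

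The scheme uses real sequences $\xi^{(s)}$, $s\ge-1$, called \emph{centres}. They satisfy
\begin{equation}\label{eq:centres}
\sup_x|\xi^{(s)}_x|\le3,\qquad\sup_x|\xi^{(r)}_x-\xi^{(s)}_x|\le\rho_s/4\quad(r>s),
\end{equation}
and their limit is the actual sequence of couplings. Let $\cP_s$ be the complex polydisc of radius $\rho_s$ around $\xi^{(s)}$, and $\frac12\cP_s$ the one of half that radius. Then $\cP_{s+1}\subset\frac12\cP_s$.

\subsection{Induction hypothesis}

At scale $s\ge0$ we have a mass $m_s\ge u/3$ and an interaction $H_s=D_s+V_s$. From now on a subscript $s$ or $r$ on $V$ denotes a scale. We write $|F_a|$ for the supremum of a coefficient over time and over the current polydisc, and
\[
W_s(a)=e^{\mu_s|a|}m_s(a)^{-q},\qquad\|F\|_W=\sup_x\sum_{a\ni x}|F_a|W(a).
\]
The hypothesis is as follows.
\begin{itemize}
\item[(H1)] The coefficients are $2$-periodic and piecewise continuous in time, and analytic on $\cP_{s-1}$. The interaction $D_s$ is diagonal and independent of time. Both $D_s$ and $V_s$ have the twisted symmetry, and are Hermitian for real $\xi$. These symmetries hold at the level of coefficients.
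\item[(H2)] The coefficients of a label $a$ are functions of $\xi|_{I_a}$. These functions and $m_s(a)$ are determined by the restrictions to $I_a$ of the centres up to $\xi^{(s-1)}$. For homogeneous $V$ the rule commutes with translations.
\item[(H3)] $\|V_s\|_{W_s}\le\delta_s^{30}$ and $\|D_s\|_{W_s}\le\delta_s^{-1/2}$.
\item[(H4)] $D_s=D_0+\sum_{r<s}\bar V_r$, where $\bar V_r$ is the time average of the diagonal part of $V_r$.
\end{itemize}
For $s=0$ we take $m_0=u$ and expand \eqref{eq:H} in matrix units. Then $\|V_0\|_{W_0}\le C\eps$ and $\|D_0\|_{W_0}\le C$, so the hypothesis holds.

\subsection{One step}

We drop the index $s$ from $\delta,L,\ell,\Delta,D,V$. Using \eqref{eq:star} with $L=L_s$, we define
\[
m^0=m_s,\qquad m^{i+1}=(m^i)^*,\qquad W^i(a)=e^{(\mu_s-2i\Delta)|a|}m^i(a)^{-q},
\]
for $i\le3$, and we abbreviate $\|\cdot\|_i=\|\cdot\|_{W^i}$.

\paragraph{Padding.} Split $V$ into its diagonal part $V^{\rm diag}$, its off-diagonal labels with $|a|>L^2$, which form $V^{\rm long}$, and the rest. In the rest, extend each $I_a$ by $\ell$ sites on both sides, and write $e_a$ as the sum of $4^\ell$ matrix units on the larger interval. Call the result $V^{\rm pad}$.

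Its labels are \emph{padded}: they are off-diagonal, have length at most $L^2+2\ell\le2L^2$, and flip none of the outer $\ell$ sites at either end. Such collars, which record the neighbouring spins that shift a denominator, play the role of the gap diagrams of \cite{Imbrie,DGHP}.

\paragraph{Resonances.} For a padded label $c=(I_c,\sigma,\sigma')$ let
\[
E_c=\sum_{b:\,I_b\subset I_c}D_b\big(\langle\sigma'|e_b|\sigma'\rangle-\langle\sigma|e_b|\sigma\rangle\big).
\]
We call $c$ \emph{resonant} if $\dist(E_c(\xi^{(s)}),\pi\Z)<2\delta$. This splits $V^{\rm pad}=V^{\rm res}+V^{\rm nr}$. The step is carried out only under the \emph{mass condition}
\begin{equation}\label{eq:NR}
\sum_{c\ni x,\ c\text{ resonant}}m^1(c)\le\delta^{1/10}\qquad\text{for all }x .
\end{equation}
The new mass is
\begin{equation}\label{eq:newmass}
m_{s+1}=\tfrac13\big(m^3+\delta^{-1/10}m^1\,\mathbf 1_{\rm resonant}+u\big).
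\end{equation}
It is a mass by Lemma \ref{lem:star} and \eqref{eq:NR}.

\paragraph{Elimination.} Put $V^{\rm el}=V^{\rm nr}+V^{\rm diag}-\bar V$. We solve
\begin{equation}\label{eq:elim}
\iu\dot\chi-[D,\chi]+V^{\rm el}=0,\qquad\chi=\chi^{\rm diag}+\sum_{c\text{ non-resonant}}\chi^{(c)} .
\end{equation}
For $\chi^{\rm diag}$ we take the primitive of $\iu(V^{\rm diag}-\bar V)$ with time average zero.

For a non-resonant $c$, let $T_c$ be the sum of the terms $D_be_b$ whose interval contains a site flipped by $c$ and is not contained in $I_c$. Suppose that $O$ is $e_c$ tensored with a diagonal operator outside $I_c$. Diagonal terms that avoid the flipped sites commute with $O$, so
\[
[D,O]=E_cO+[T_c,O].
\]
The $2$-periodic solution of $\iu\dot g-E_cg+f=0$ is
\[
(G_cf)(t)=\frac{\iu}{1-e^{-2\iu E_c}}\int_0^2e^{-\iu E_cv}f(t-v)\,dv .
\]
Hence the part of \eqref{eq:elim} that belongs to $c$ is solved by
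\begin{equation}\label{eq:chi}
\chi^{(c)}=\sum_{n\ge0}(-1)^n\big(G_c^{n+1}V^{\rm pad}_c\big)\,\ad_{T_c}^n(e_c).
\end{equation}

\paragraph{The new Hamiltonian.} The interaction
\[
H_{s+1}=e^{\ad_\chi}H_s+\iu\sum_{n\ge0}\frac{\ad_\chi^n\dot\chi}{(n+1)!}
\]
describes the same dynamics in a rotated frame:
\begin{equation}\label{eq:frame}
(\partial_t+\iu\,\ad_{H_{s+1}})\,e^{\ad_\chi}=e^{\ad_\chi}\,(\partial_t+\iu\,\ad_{H_s}).
\end{equation}
By \eqref{eq:elim}, $H_{s+1}=D_{s+1}+V_{s+1}$, with
\begin{equation}\label{eq:new}
D_{s+1}=D+\bar V,\qquad V_{s+1}=V^{\rm long}+V^{\rm res}+\sum_{n\ge1}\ad_\chi^n\Big(\frac V{n!}-\frac{V^{\rm el}}{(n+1)!}\Big).
\end{equation}

\paragraph{Symmetries and locality.} Exchanging $\sigma$ and $\sigma'$ reverses the sign of $E_c$. Applying $\Gamma$ to $c$ leaves $E_c$ unchanged, because $D$ is $\Gamma$-invariant. So the resonant set is invariant under both operations, and $\chi$ has the twisted symmetry and is anti-Hermitian for real $\xi$. Each label produced above contains the intervals of all the labels used to produce it. Thus (H1), (H2) and (H4) pass to scale $s+1$, once convergence is established.

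Finally, $G_c$ maps constants to constants. In the static case, therefore, nothing depends on time.

\section{Inductive bounds}\label{sec:bounds}

We assume (H1)--(H4) at scale $s$ and the mass condition \eqref{eq:NR}. Our aim is to prove (H3) at scale $s+1$. In this section suprema are taken over $\cP_s$, unless stated otherwise.

\subsection{Bounds on denominators}

\begin{lemma}\label{lem:slope}
Let $c$ be padded. On $\frac12\cP_{s-1}$ we have $|\partial_{\xi_y}E_c|\le3$ for all $y$, and there is a site $y\in I_c$ for which $\partial_{\xi_y}E_c$ lies within $\delta_0$ of $2$, or within $\delta_0$ of $-2$. If $c$ is non-resonant, then $\|G_c\|\le C/\delta$ on $\cP_s$, as an operator in the supremum norm.
\end{lemma}

\begin{proof}
The contribution of $D_0$ to $\partial_{\xi_y}E_c$ is the change of $S_y$ between $\sigma$ and $\sigma'$, which is $0$ or $\pm2$. It is non-zero for a flipped site in case (F). In case (B) it is non-zero for the bond to the left of the leftmost flipped site, and this bond lies in $I_c$.

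Only labels $b\ni y$ depend on $\xi_y$. By (H3) at the earlier scales and Cauchy's estimate, the terms $\bar V_r$ contribute at most $\sum_r2\delta_r^{30}/\rho_{r-1}\le\delta_0$. This proves the first claim. It does not use \eqref{eq:NR} at scale $s$.

On $\cP_s$ it follows that $|E_c-E_c(\xi^{(s)})|\le6L^2\rho_s\le\delta$, and $E_c(\xi^{(s)})$ is real. For non-resonant $c$ we thus have $|\mathrm{Im}\,E_c|\le\delta$ and $\dist(E_c,\pi\Z)\ge\delta$. The formula for $G_c$ gives the bound.
\end{proof}

\subsection{Bounds on local terms}

Let $c$ be a product of a connected list $b_0,\dots,b_n$, and let $\mathsf o=\sum_j|b_j|-|c|\ge0$ be the overlap. For $i=0,1,2$, definition \eqref{eq:star} gives
\begin{equation}\label{eq:prod}
W^{i+1}(c)\le e^{-\Delta|c|}\,e^{-\mu_*\mathsf o}\prod_{j=0}^nL^{4q}W^i(b_j).
\end{equation}
Indeed, $m^{i+1}(c)^{-q}\le\prod_jL^{4q}e^{\Delta|b_j|}m^i(b_j)^{-q}$. We write $e^{(\mu_s-2i\Delta-\Delta)|c|}$ as the product of the corresponding factors for the $b_j$, times $e^{-(\mu_s-2i\Delta-\Delta)\mathsf o}$, and use $\mu_s-5\Delta\ge\mu_*$.

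The case $n=0$ shows that $\|F\|_{i+1}\le L^{4q}\|F\|_i$ for every $F$. Since $e^{-\Delta L^2}=\delta^q$, it also shows that
\begin{equation}\label{eq:long}
\|V^{\rm long}\|_1\le L^{4q}\delta^{30+q}.
\end{equation}

\begin{lemma}\label{lem:pad}
$\|V^{\rm pad}\|_1\le\delta^{25}$.
\end{lemma}

\begin{proof}
Each extension of a label $a$ is a product of $a$ and two diagonal labels of length $\ell+1$, which overlap $I_a$ in its endpoints. Since $m_s\ge u/3$, each of these two labels has weight $W^0$ at most $3^q(16^qe^{\mu_s})^{\ell+1}$. There are $4^\ell$ extensions. If one of them contains $x$, then $I_a$ contains one of the $2\ell+1$ sites nearest to $x$. By \eqref{eq:prod},
\[
\|V^{\rm pad}\|_1\le C(2\ell+1)L^{12q}\big(4\cdot16^{2q}e^{2\mu_s}\big)^\ell\,\|V\|_0 .
\]
With $\ell\le2L/\mu_*+1$ and $\mu_s\le\mu_*+1$, the $\ell$-th power is at most $C\delta^{-4.2}$. Now use (H3).
\end{proof}

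\begin{lemma}\label{lem:chi}
The series \eqref{eq:chi} converge, and $\|\chi\|_2\le\delta^{23}$.
\end{lemma}

\begin{proof}
Expand $\ad_{T_c}^n(e_c)$. A term is specified by labels $b_1,\dots,b_n$ from $T_c$ and by one of $2^n$ choices of multiplying them from the left or from the right.

Each $I_{b_j}$ contains a flipped site and leaves $I_c$, so it covers one of the two collars. This has two consequences. First, $\mathsf o\ge n\ell$, so that $e^{-\mu_*\mathsf o}\le\delta^{2n}$. Second, $I_{b_j}$ contains an endpoint of $I_c$, so that the sum of $|D_{b_j}|W^1(b_j)$ over $b_j$ is at most $2\|D\|_1$.

Fix a site $x$ and consider the resulting labels that contain $x$ and have length $N$. For these, $I_c$ contains one of the $2N-1$ sites nearest to $x$. By \eqref{eq:prod} and Lemma \ref{lem:slope},
\[
\Big\|\sum_c\chi^{(c)}\Big\|_2\le\frac{CL^{4q}}\delta\|V^{\rm pad}\|_1\sum_{N\ge1}2Ne^{-\Delta N}\sum_{n\ge0}\Big(\frac C\delta\,L^{4q}\delta^2\|D\|_1\Big)^n .
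\]
The last bracket is at most $CL^C\delta^{1/2}\le1/2$ by (H3). So the right side is at most $CL^C\delta^{24}$. Finally, $\|\chi^{\rm diag}\|_2\le C\|V\|_2\le CL^C\delta^{30}$.
\end{proof}

We have $\partial_tG_cf=-\iu E_cG_cf+\iu f$ and $|E_c|\le C|c|\le CL^2$. The same estimate therefore shows that $\|\dot\chi\|_2$ is finite.

\subsection{Combinatorics of the commutator series}

\begin{lemma}\label{lem:lie}
For every interaction $F$,
\[
\sum_{n\ge1}\frac1{n!}\|\ad_\chi^nF\|_3\le CL^C\|\chi\|_2\|F\|_2 .
\]
\end{lemma}

\begin{proof}
Put $g=L^{4q}\|\chi\|_2$, so that $g\le\Delta/4$. A term of $\ad_\chi^nF$ is specified by a label $a$ of $F$, labels $b_1,\dots,b_n$ of $\chi$, and $2^n$ choices of sides. Each $b_j$ must overlap the union of $I_a$ and the previous intervals.

Fix $x$ and the length $N$ of the resulting label, and apply \eqref{eq:prod}. The sum over $a$ gives at most $2NL^{4q}\|F\|_2$. Each $b_j$ meets an interval of length at most $N$, which is determined by the previous choices, so its sum gives at most $Ng$. The total is at most
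\[
L^{4q}\|F\|_2\sum_{N\ge1}2Ne^{-\Delta N}\big(e^{2Ng}-1\big)\le4gL^{4q}\|F\|_2\sum_{N\ge1}N^2e^{-\Delta N/2}.\qedhere
\]
\end{proof}

For an observable $O=\sum_aO_ae_a$, write $|O|_\mu=\sum_a|O_a|e^{\mu|a|}$. We repeat the last argument without masses and without the sum over the position of $a$. This gives, for $1\le\mu\le\mu_*$,
\begin{equation}\label{eq:obs}
\big|(e^{\pm\ad_\chi}-1)O\big|_{\mu-\Delta}\le|O|_\mu\sum_{N\ge1}e^{-\Delta N}\big(e^{2N\delta^{23}}-1\big)\le\delta^{22}|O|_\mu .
\end{equation}

\subsection{Bound on the remainder}

By \eqref{eq:newmass}, $W_{s+1}\le3^qW^3$ on all labels, and $W_{s+1}\le(3\delta^{1/10})^qW^1$ on resonant labels. We apply this to the three terms of $V_{s+1}$ in \eqref{eq:new}. With \eqref{eq:long} and Lemmas \ref{lem:pad}--\ref{lem:lie},
\[
\|V_{s+1}\|_{W_{s+1}}\le CL^C\big(\delta^{30+q}+\delta^{22}\delta^{25}+\delta^{23}\delta^{25}\big)\le\delta^{45}=\delta_{s+1}^{30}.
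\]
Likewise,
\[
\|D_{s+1}\|_{W_{s+1}}\le CL^C\delta^{-1/2}\le\delta^{-3/4}=\delta_{s+1}^{-1/2}.
\]
This is (H3) at scale $s+1$, and the induction step is complete.

\section{Conclusion of the proof}\label{sec:end}

\subsection{Probabilistic estimates}

\begin{lemma}\label{lem:prob}
Fix centres up to $\xi^{(s-1)}$ for which the scheme reaches scale $s$. Let $\xi^{(s)}$ be random and satisfy \eqref{eq:centres}. Suppose that on every interval of length at most $2L_s^2$,
\[
\xi^{(s)}_y=\eta_y+h\zeta_y,\qquad\rho_{s-1}/C\le h\le\rho_{s-1}/4,
\]
where the $\zeta_y$ are independent, uniform on $[-1,1]$, and independent of $\eta$. Then \eqref{eq:NR} fails at a given site $x$ with probability at most $C\delta_s^{1/10}$.
\end{lemma}

\begin{proof}
By (H2), the mass $m^1$ and the functions $E_c$ do not depend on $\xi^{(s)}$. Let $c$ be padded, and let $y$ be the site given by Lemma \ref{lem:slope}. Condition on $\eta$ and on the variables $\zeta_{y'}$ with $y'\in I_c\setminus\{y\}$.

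Then $E_c(\xi^{(s)})$ is a real monotone function of $\zeta_y$, with slope between $h$ and $3h$ in absolute value. Its range meets at most one of the resonance windows, which have length $4\delta_s$. So $c$ is resonant with probability at most
\[
2\delta_s/h\le C\delta_s/\rho_{s-1}=C\delta_s^{1/5}.
\]
Since $m^1$ is a mass, the sum in \eqref{eq:NR} has expectation at most $C\delta_s^{1/5}$. Markov's inequality finishes the proof.
\end{proof}

We now take the couplings \eqref{eq:xi}. Let $j_s$ be the smallest $j$ with $\sum_{i>j}2^{-Ai}\le\rho_s/4$, and let $\xi^{(s)}$ be the sum \eqref{eq:xi} restricted to $j\le j_s$. Then \eqref{eq:centres} holds, $j_s>j_{s-1}$, and
\[
\rho_s/C\le2^{-A(j_s+1)}\le\rho_s/4,\qquad2^{j_s}\le C\rho_s^{-1/A}\le C\delta_s^{-3/50}.
\]

Condition on the variables $\zeta_{j,n}$ with $j\le j_{s-1}$. They decide whether the scheme reaches scale $s$ for all $k\in\mathcal K$. Suppose that it does. For $j=j_{s-1}+1$, the number $2^{\gamma j}$ is exponentially large in $L_s$. By (C1), the colours $k_j(y)$ are therefore distinct on every interval of length at most $2L_s^2$. So Lemma \ref{lem:prob} applies with $h=2^{-Aj}$.

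By (H2) and homogeneity, condition \eqref{eq:NR} at $x$ depends on $k$ and $x$ only through the colours of level at most $j_s$ in a window of length at most $5L_s^2$ around $x$. By (C2), as $k$ and $x$ vary, there are at most $CL_s^2\delta_s^{-3/50}$ different conditions. The probability that \eqref{eq:NR} fails for some $s$, $k$ and $x$ is thus at most
\[
\sum_{s\ge0}CL_s^2\,\delta_s^{1/10-3/50}=\sum_{s\ge0}CL_s^2\,\delta_s^{1/25}\le\eps^{1/1000}.
\]
Outside this event the scheme runs at all scales.

\subsection{Construction of the integrals of motion}

We evaluate all coefficients at the actual real couplings, which lie in every $\cP_s$. Let $\chi_s$ be the generator at scale $s$. Each $e^{\ad_{\chi_s(t)}}$ is an automorphism, namely the time-one dynamics of a Hermitian interaction. Put
\[
\Theta_s(t)=e^{\ad_{\chi_{s-1}(t)}}\circ\cdots\circ e^{\ad_{\chi_0(t)}} .
\]
Since $\sum_s\Delta_s\le1$, repeated use of \eqref{eq:obs} gives
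\[
\big|(\Theta_{s+1}^{\pm1}-\Theta_s^{\pm1})O\big|_{\mu_*-1}\le2\delta_s^{22}|O|_{\mu_*}.
\]
So $\Theta_s(t)$ and its inverse converge on local observables, and hence on all observables. The limits are mutually inverse automorphisms $\Theta(t)^{\pm1}$. We set $\Theta=\Theta(0)$.

If $O$ is supported at $x$, then all labels in these expansions contain $x$. Item 3 of Theorem \ref{thm:main} follows because $C\delta_0^{22}\le\sqrt\eps$.

By (H3) and (H4), the $D_s$ converge to an interaction $D$, and
\begin{equation}\label{eq:limit}
\sup_x\sum_{a\ni x}|(H_s-D)_a|\,e^{\mu_*|a|}\le3\delta_s^{30}.
\end{equation}
The same bound for $D-D_0$, with $s=0$, and (H1) give item 2.

Now let $O(t)=\cD_{-t}(e_a)$ for a label $a$. This equals $e_a$ times the exponential of a sum of diagonal terms, each of which meets $I_a$. Expanding the exponential shows that $|O(t)|_{\mu_*}$ and $|\dot O(t)|_{\mu_*}$ are bounded on bounded time intervals. Since $\dot O=-\iu[D,O]$, identity \eqref{eq:frame} gives, away from the break points,
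\[
\partial_t\,\cU_t\big(\Theta_s(t)^{-1}O(t)\big)=\cU_t\,\Theta_s(t)^{-1}\big(\iu[H_s(t)-D,O(t)]\big).
\]
By \eqref{eq:limit} the right side tends to zero in norm, uniformly on bounded time intervals. We integrate and let $s\to\infty$. The $e_a$ span a dense set, so
\begin{equation}\label{eq:conj}
\cU_t=\Theta^{-1}\circ\cD_t\circ\Theta(t).
\end{equation}

The twisted symmetry of the $\chi_s$ gives $\Theta(1)=\Gamma\circ\Theta\circ\Gamma$. Inserting this in $\cF=\cU_1\circ\Gamma$ proves item 1. Item 4 follows from item 1 and the corresponding properties of the $Z_x$. In the static case $\Theta(t)=\Theta$, and \eqref{eq:conj} is item 5. Theorem \ref{thm:main} is proved. \qed

\subsection{Proof of Theorem \ref{thm:dtc}}

Item 3 gives $\|\tau_x-Z_x\|\le\sqrt\eps$, and item 4 gives $\cF^n(\tau_x)=(\pm1)^n\tau_x$. The first claim follows because $\cF$ preserves the norm.

For the second claim, let $\|O\|=\|O'\|=1$. Since $\Gamma$ commutes with $\cD_t$, we have to bound $[\cD_n\Gamma^n\Theta(O),\Theta(O')]$. Expand $\Gamma^n\Theta(O)$ and $\Theta(O')$ as in item 3. Terms with an interval longer than $r/3$ contribute at most $Ce^{-r/3}$.

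The remaining pairs of terms live on intervals $I,I'$ at distance at least $r/3$. Since $D$ is diagonal, only its terms that meet $I$ act on the first one. Those that also meet $I'$ contain an endpoint of $I$ and are longer than $r/3$. By item 2 their total norm is at most $Ce^{-r/3}$. Omitting them changes the evolved term by at most $C|n|e^{-r/3}$ times its norm, and makes the commutator vanish. Summing over $I$ and $I'$ proves the claim. \qed

\subsection{Proof of Theorem \ref{thm:dense}}

We use the Lov\'asz local lemma \cite{AS} in the following form. Consider finitely many events of probability at most $p$, each independent of the family of all but at most $d$ of the others. If $ep(d+1)\le1$, then with positive probability none of them occurs.

Set $\xi^{(-1)}=\xi^0$ and
\[
\xi^{(s)}=\xi^{(s-1)}+\tfrac18\rho_{s-1}\zeta^{(s)},\qquad\zeta^{(s)}\in[-1,1]^\Z .
\]
Then \eqref{eq:centres} holds for any choice of the $\zeta^{(s)}$, and the limit is within $\rho_{-1}/4\le\eps^{1/40}$ of $\xi^0$.

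Suppose that the scheme has reached scale $s$, and let $\zeta^{(s)}$ have independent uniform entries. By Lemma \ref{lem:prob}, condition \eqref{eq:NR} fails at $x$ with probability at most $C\delta_s^{1/10}$. By (H2), this event depends only on the entries within distance $2L_s^2$ of $x$. The local lemma applies with $d=8L_s^2$, so \eqref{eq:NR} can be satisfied at any finite set of sites.

Resonance of a label is an open condition on $\zeta^{(s)}$, and the sum in \eqref{eq:NR} is finite with fixed positive weights. So \eqref{eq:NR} at $x$ defines a closed subset of the compact space $[-1,1]^\Z$. Some $\zeta^{(s)}$ therefore satisfies it at all sites, and we continue with that choice. The construction of the integrals of motion did not use homogeneity, and it applies unchanged. \qed

\section*{Appendix: proof of Lemma \ref{lem:star}}

\paragraph{Number of products.} We first show that a connected multiset $\{b_0,\dots,b_n\}$ has at most $\prod_i(|b_i|+1)^2$ products.

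Fix an order with non-zero product. Call $b_i$ \emph{visible} at $x$ if it is the rightmost factor whose interval contains $x$. The visible factor fixes the initial spin at $x$. The final spin is then fixed by the number of factors that flip $x$, which does not depend on the order. So the product is determined once we know the visible factor at every site.

Let $J_i\subset I_{b_i}$ be the smallest interval, possibly empty, containing the sites where $b_i$ is visible. Suppose that $b_i$ is visible at $x$, and that $x\in J_{i'}$ with $i'\ne i$. Then $b_i$ stands to the right of $b_{i'}$, so $b_{i'}$ is visible nowhere in $I_{b_i}$. The endpoints of $J_{i'}$ thus lie outside $I_{b_i}$, on either side of $x$, and $J_{i'}$ strictly contains $J_i$.

Hence the visible factor at $x$ is the one with the shortest $J_i$ containing $x$. The intervals $J_i$ therefore determine the product, and $J_i$ has at most $(|b_i|+1)^2$ possible values.

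\paragraph{Sum over multisets.} Put
\[
v(b)=(|b|+1)^2L^{-4}e^{-|b|/L}m(b),\qquad\eta=\frac1{4L}.
\]
By the first part, $\sum_{c\ni x}m^*(c)$ is at most the sum of $\prod_{b\in M}v(b)$ over the connected multisets $M$ that cover $x$. We bound this by the usual tree argument for cluster expansions \cite{KP}. For $n\ge1$ we have $(n+1)^2e^{-n/(2L)}\le9L^2$. Since $L\ge36$, it follows that
\begin{equation}\label{eq:KP}
\sum_{b\ni y}v(b)e^{2\eta|b|}\le9L^{-2}\le\eta\qquad\text{for all }y .
\end{equation}

A \emph{tree rooted at $y$} consists of a label $b\ni y$ and, for each $y'\in I_b$, a finite and possibly empty multiset of trees rooted at $y'$. Its weight is the product of $v$ over all its labels.

We claim that the trees of depth at most $n$ rooted at a given site have total weight at most $\eta$. If this holds for $n$, then the multisets of such trees at one site have total weight
\[
\prod_{\text{trees}}(1-\text{weight})^{-1}\le e^{2\eta}.
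\]
Then \eqref{eq:KP} gives the claim for $n+1$. The induction starts from the empty family of trees.

Every connected multiset that covers $x$ is the multiset of labels of some tree rooted at $x$, as one sees by choosing a spanning tree of its overlap graph. Hence $\sum_{c\ni x}m^*(c)\le\eta\le1$. Positivity follows from the term $M=\{c\}$. \qed

\begin{thebibliography}{99}\small
\bibitem{KLMS} V. Khemani, A. Lazarides, R. Moessner, S. L. Sondhi, Phase structure of driven quantum systems, Phys. Rev. Lett. 116, 250401 (2016).
\bibitem{EBN16} D. V. Else, B. Bauer, C. Nayak, Floquet time crystals, Phys. Rev. Lett. 117, 090402 (2016).
\bibitem{vKKS} C. W. von Keyserlingk, V. Khemani, S. L. Sondhi, Absolute stability and spatiotemporal long-range order in Floquet systems, Phys. Rev. B 94, 085112 (2016).
\bibitem{Mi} X. Mi et al., Time-crystalline eigenstate order on a quantum processor, Nature 601, 531 (2022).
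\bibitem{Ponte} P. Ponte, Z. Papi\'c, F. Huveneers, D. A. Abanin, Many-body localization in periodically driven systems, Phys. Rev. Lett. 114, 140401 (2015).
\bibitem{ADH} D. A. Abanin, W. De Roeck, F. Huveneers, Theory of many-body localization in periodically driven systems, Ann. Phys. 372, 1 (2016).
\bibitem{ADHH} D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems, Commun. Math. Phys. 354, 809 (2017).
\bibitem{EBN17} D. V. Else, B. Bauer, C. Nayak, Prethermal phases of matter protected by time-translation symmetry, Phys. Rev. X 7, 011026 (2017).
\bibitem{DHMP} W. De Roeck, F. Huveneers, B. Meeus, O. A. Pro\'sniak, Rigorous and simple results on very slow thermalization, or quasi-localization, of the disordered quantum chain, arXiv:2308.08462.
\bibitem{MLL} B. T. McDonough, M. Lemm, A. Lucas, Non-perturbatively slow spread of quantum correlations in non-resonant systems, arXiv:2510.11831.
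\bibitem{Sun} Y. Sun, Slow information spreading in quasi-periodic quantum spin chains, arXiv:2611.34827.
\bibitem{Imbrie} J. Z. Imbrie, On many-body localization for quantum spin chains, J. Stat. Phys. 163, 998 (2016).
\bibitem{DGHP} W. De Roeck, L. Giacomin, F. Huveneers, O. Pro\'sniak, Absence of normal heat conduction in strongly disordered interacting quantum chains, arXiv:2408.04338.
\bibitem{Huv} F. Huveneers, Many-body localization: an introduction for mathematicians, arXiv:2609.39462.
\bibitem{EK} A. Elgart, A. Klein, Many-body localization for the random XXZ spin chain in fixed energy intervals, arXiv:2602.01441.
\bibitem{Mas} V. Mastropietro, Localization in interacting fermionic chains with quasi-random disorder, arXiv:1604.08264.
\bibitem{Iyer} S. Iyer, V. Oganesyan, G. Refael, D. A. Huse, Many-body localization in a quasiperiodic system, Phys. Rev. B 87, 134202 (2013).
\bibitem{DH} W. De Roeck, F. Huveneers, Stability and instability towards delocalization in many-body localization systems, Phys. Rev. B 95, 155129 (2017).
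\bibitem{Poschel} J. P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, Commun. Math. Phys. 88, 447 (1983).
\bibitem{Chul} V. Chulaevsky, Uniform Anderson localization, unimodal eigenstates and simple spectra in a class of ``haarsh'' deterministic potentials, J. Funct. Anal. 267, 4280 (2014).
\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60, 061101 (2019).
\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Commun. Math. Phys. 157, 245 (1993).
\bibitem{EHD} D. V. Else, W. W. Ho, P. T. Dumitrescu, Long-lived interacting phases of matter protected by multiple time-translation symmetries in quasiperiodically driven systems, Phys. Rev. X 10, 021032 (2020).
\bibitem{AS} N. Alon, J. H. Spencer, \emph{The Probabilistic Method}, Wiley, Chapter 5.
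\bibitem{KP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103, 491 (1986).
\end{thebibliography}

\end{document}
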